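\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ran}{Ran}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}

\title[Thick sets and the Schr\"odinger equation]{Thick sets, thin spectral windows and the Schr\"odinger equation in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This note concerns the concentration of spectrally localized functions in negative curvature. Thick sets are known to support a spectral estimate whose constant is exponential in the frequency $\Lambda$. We prove that the constant stays bounded on windows of width $c/\log\Lambda$. This holds in every dimension, on all simply connected manifolds with pinched negative curvature and bounded $\nabla\mathrm{Rm}$. As a consequence, a measurable subset of such a manifold observes the Schr\"odinger equation, in any time, if and only if it is thick. The width is optimal, and the bound on $\nabla\mathrm{Rm}$ cannot be dropped. We also prove that all quasimodes of width $o(1/\log\Lambda)$ on the universal cover of a closed negatively curved manifold equidistribute on the base.
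\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Assumption and main results}

Let $(M,g)$ be a smooth, complete, connected Riemannian manifold of dimension $n\ge2$, with Laplacian $\Delta\le0$. For an interval $I$, set $\Pi_I=\mathbf 1_I(\sqrt{-\Delta})$. We write $\|\cdot\|$ and $\|\cdot\|_\omega$ for the norms of $L^2(M)$ and $L^2(\omega)$. A measurable set $\omega$ is \emph{thick} if there are $R,\gamma>0$ with
\begin{equation}\label{thick}
\vol(\omega\cap B(z,R))\ge\gamma\vol B(z,R)\qquad\text{for all }z\in M.
\end{equation}
Rouveyrol \cite{Rou} showed that on $\mathbb H^2$ thickness is equivalent to the spectral estimate
\begin{equation}\label{spec}
\|u\|\le Ce^{C\Lambda}\|u\|_\omega,\qquad u\in\Ran\Pi_{[0,\Lambda]}.
\end{equation}
The exponential loss is harmless for the heat equation, because dissipation beats it. The Schr\"odinger equation conserves mass, and controlling it requires a constant that does not depend on the frequency. We show that in negative curvature thickness alone provides one.

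\begin{assumption}\label{ass}
$M$ is simply connected, its sectional curvatures lie in $[-b^2,-a^2]$ with $a>0$, and the covariant derivative $\nabla\mathrm{Rm}$ of its curvature tensor is bounded.
\end{assumption}

This covers the real, complex, quaternionic and octonionic hyperbolic spaces, and the universal cover of every closed manifold of negative curvature.

\begin{theorem}\label{main}
Let $M$ satisfy Assumption \ref{ass}. For a measurable set $\omega\subset M$, the following are equivalent.
\begin{enumerate}
\item $\omega$ is thick.
\item There are $c,C>0$ such that, for every $\Lambda\ge0$,
\begin{equation}\label{window}
\|u\|\le C\|u\|_\omega,\qquad u\in\Ran\Pi_{[\Lambda,\,\Lambda+c/\log(2+\Lambda)]}.
\end{equation}
\item For every $E\subset\R$ of positive measure there is $C_E$ such that
\begin{equation}\label{obs}
\|u_0\|^2\le C_E\int_E\|e^{it\Delta}u_0\|_\omega^2\,dt,\qquad u_0\in L^2(M).
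\end{equation}
\item Inequality \eqref{obs} holds for $E=(0,T)$ and some $T>0$.
\end{enumerate}
In that case one can take $C_{(0,T)}\le\exp\big(CT^{-1}\log(2+T^{-1})\big)$ for $0<T\le1$.
\end{theorem}

By duality, the Schr\"odinger equation on $M$ is exactly controllable from $\omega$ in arbitrarily short time if $\omega$ is thick, and in no time otherwise. The set may be non-periodic, have empty interior, and miss tubes around entire geodesics. The theorem is sharp in two ways.

\begin{theorem}\label{sharp}
\begin{enumerate}
\item[(a)] There is a thick open set in $\mathbb H^n$ for which \eqref{window} fails on the windows $[\Lambda-w(\Lambda),\Lambda+w(\Lambda)]$ whenever $w(\Lambda)\log\Lambda\to\infty$.
\item[(b)] For every $\varepsilon>0$ there is a smooth complete metric on $\R^2$, with curvature in $[-1-\varepsilon,-1+\varepsilon]$, and a thick set for which \eqref{obs} fails on every bounded time interval.
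\end{enumerate}
\end{theorem}

Bounded curvature suffices for \eqref{spec} (see Appendix \ref{appA}). So in (b) the heat equation is observable and the Schr\"odinger equation is not.

For periodic sets, the method gives the exact high-frequency constant.

\begin{theorem}\label{que}
Let $p:M\to X$ be the universal cover of a closed manifold of negative curvature. Suppose that $\lambda_k\to\infty$, $\|u_k\|=1$ and $\|(\Delta+\lambda_k^2)u_k\|=o(\lambda_k/\log\lambda_k)$. Then for every $V\in L^\infty(X)$,
\[
\int_M(V\circ p)\,|u_k|^2\,d\vol\longrightarrow\frac1{\vol X}\int_XV\,d\vol .
\]
\end{theorem}

No subsequence is discarded. This is the equidistribution that the quantum unique ergodicity conjecture \cite{RS} predicts on $X$, proved here for $L^2$ quasimodes of the cover. It says nothing about eigenfunctions of $X$ itself.

Finally, the characterization survives some trapping.

\begin{theorem}\label{cc}
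Let $M$ be a non-compact convex cocompact hyperbolic manifold. Suppose that $n=2$, or that its limit set has dimension less than $(n-1)/2$. Then conditions (1), (3) and (4) of Theorem \ref{main} are equivalent on $M$.
\end{theorem}

\subsection{Some bibliography on thick sets and observability}

Thick sets originate in the uncertainty principle of Logvinenko and Sereda \cite{LS}. They are the observable sets of the Euclidean heat equation \cite{EV,WWZZ}. After \cite{Rou}, the equivalence between \eqref{thick} and \eqref{spec} was extended to surfaces with hyperbolic ends by Deleporte and Rouveyrol \cite{DR}. Deleporte, Lagac\'e and Rouveyrol \cite{DLR} then extended it to all manifolds of bounded curvature. We use their result for bounded frequencies.

Much less is known for the Schr\"odinger equation. On $\R$, observability is equivalent to thickness \cite{HWW,MP}. On $\R^n$ thickness is necessary \cite{MP}, periodic open sets are sufficient \cite{Tau}, and so are periodic sets of positive measure when $n=2$ \cite{LM}. As far as we know, it is open whether \eqref{obs} holds for all thick subsets of $\R^n$, $n\ge2$. Our argument does not apply there.

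On closed negatively curved surfaces, every nonempty open set is observable, by work of Dyatlov, Jin and Nonnenmacher \cite{DJ,Jin,DJN} based on the fractal uncertainty principle \cite{BD}. Kim and Miller \cite{KM} constrain the support of semiclassical measures on higher-dimensional closed hyperbolic manifolds. The closest result to Theorem \ref{main} is due to Fu, Gong and Wang \cite{FGW}. They extend the estimates of \cite{DJ} to flat bundles, and deduce observability from periodic open sets on virtually abelian covers of closed hyperbolic surfaces. To our knowledge, Theorem \ref{main} is new already on $\mathbb H^2$, and its proof uses no fractal uncertainty principle.

Several of our tools are classical. Radial energy identities go back to Kato \cite{Kato}. Commutators involving the logarithm of the tangential frequency appear in the Mourre theory of hyperbolic ends \cite{FH,Bou}. The passage from resolvent estimates to high-frequency observability is that of Burq and Zworski \cite{BZ}. The new ingredients are the inequality \eqref{mono}, which needs no separation of variables, and its use to describe quasimodes locally.

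\subsection{Scheme of the proof}

Take polar coordinates $(r,\theta)$ about a distant point. In negative curvature, the tangential frequency of a wave decays exponentially as the wave moves outwards. A wave of frequency $\lambda$ therefore has tangential frequency larger than $1$ only along a length $O(\log\lambda)$. A quasimode of width $\delta$ is spread over a length $1/\delta$. If $\delta\log\lambda$ is small, most of its mass should thus be locally of the form $\alpha e^{i\lambda r}+\beta e^{-i\lambda r}$, up to the volume factor. Such a function cannot be small on a set of positive relative measure, however rough the set is.

Lemma \ref{plane} makes this description precise. In Subsection \ref{s1} we deduce the sufficiency of thickness from it. The lemma is proved in Subsection \ref{s2}, by using the resolvent of the tangential Laplacian as a multiplier. Subsection \ref{s3} contains the geometric estimates and Subsection \ref{s4} the necessary condition. Section \ref{other} proves Theorems \ref{sharp}--\ref{cc}. Appendix \ref{appA} states the results that we quote, and Appendix \ref{appB} derives observability from a resolvent estimate.

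The letters $c,C$ denote positive constants that may change from line to line. They never depend on $u$ or $\lambda$.

\section{Proof of Theorem \ref{main}}

\subsection{Proof of the window estimate and of observability}\label{s1}

Let $M$ have bounded curvature. Consider an open subset identified with $(0,\infty)_r\times\Sigma_\theta$, where $\Sigma$ is a closed manifold with a smooth measure $d\theta$, and in which
\[
g=dr^2+g_r,\qquad d\vol=J\,dr\,d\theta .
\]
Let $S$ be the shape operator of the level sets of $r$, let $H=\operatorname{tr}S=\partial_r\log J$, and let $\nabla_T$ be the gradient of $g_r$. We call this subset an \emph{expanding region} if, for some $a,C_0>0$,
\begin{equation}\label{exp}
a\le S\le C_0,\qquad|\nabla_TH|+|\nabla_T\log J|\le C_0\qquad\text{for }r\ge1.
\end{equation}
The constants below depend on the region only through $a$, $C_0$, $n$ and the curvature bound.

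\begin{lemma}\label{geom}
Under Assumption \ref{ass}, polar coordinates about any point $o$ define an expanding region, with constants independent of $o$.
\end{lemma}

Fix $R\ge1$ and a maximal $1$-separated subset of $M$. Let $z_j=(r_j,\theta_j)$ be those of its points that lie in the region and have $r_j\ge R+1$. Define boxes
\[
\cB_j=I_j\times D_j,\qquad I_j=[r_j-R,r_j+R],
\]
where $D_j$ is the ball of $(\Sigma,g_{r_j})$ with centre $\theta_j$ and radius $Re^{C_0R}$. By \eqref{exp},
\[
B(z_j,R)\subset\cB_j\subset B(z_j,R'),\qquad R'=R+Re^{C_0R}.
\]
By volume doubling the boxes have bounded overlap. On $\cB_j$, the metric $g_r$ is comparable to $g_{r_j}$, and $J$ is comparable to $J(z_j)$. Integrals over boxes are taken with respect to $dr\,d\theta$, and $|\cB_j|$ is the corresponding measure.

\begin{lemma}[Local plane waves]\label{plane}
Let $\lambda\ge2$ and $u\in C_c^\infty(\{r>1\})$ with $\|u\|=1$. Set
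\[
v=J^{1/2}u,\qquad\delta=\lambda^{-1}\big(1+\|(\Delta+\lambda^2)u\|\big),
\]
and suppose that $\delta\le1$. Then there are functions $p_j(r)=\alpha_je^{i\lambda r}+\beta_je^{-i\lambda r}$ such that
\begin{equation}\label{pw}
\sum_j\int_{\cB_j}|v-p_j|^2\le C_R\big(\delta\log\lambda+\delta^{1/3}\big).
\end{equation}
\end{lemma}

We postpone the proofs of both lemmas and draw the consequences first.

\begin{proposition}\label{resprop}
Let $\omega$ satisfy \eqref{thick} with $R\ge1$. There are $C,\lambda_0$ such that, for $\lambda\ge\lambda_0$ and $u\in C_c^\infty(\{r>R+2\})$,
\begin{equation}\label{res}
\|u\|\le C\frac{\log\lambda}{\lambda}\|(\Delta+\lambda^2)u\|+C\|u\|_\omega .
\end{equation}
\end{proposition}

\begin{proof}
Thickness, doubling and the comparability of $J$ give $|\omega\cap\cB_j|\ge c|\cB_j|$. For a suitable phase $\vartheta_j$,
\[
|p_j(r)|\ge(|\alpha_j|+|\beta_j|)\,|\cos(\lambda r+\vartheta_j)|.
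\]
Since $\lambda\ge2$, the subset of $I_j$ where this cosine is at most $s$ in modulus has relative measure at most $Cs$. Taking $s$ small, we obtain
\begin{equation}\label{cos}
\int_{\cB_j}|p_j|^2\le(|\alpha_j|+|\beta_j|)^2|\cB_j|\le C\int_{\omega\cap\cB_j}|p_j|^2 .
\end{equation}
Let $\|u\|=1$. The boxes cover the support of $u$. If $\delta\le1$, then \eqref{pw} and \eqref{cos} give
\[
1\le\sum_j\int_{\cB_j}|v|^2\le C\|u\|_\omega^2+C\big(\delta\log\lambda+\delta^{1/3}\big).
\]
Suppose that $\lambda$ is large and $\|(\Delta+\lambda^2)u\|\le c\lambda/\log\lambda$ with $c$ small. Then $\delta\le1$ and the last term is at most $1/2$, which proves \eqref{res}. In the opposite case \eqref{res} is trivial.
\end{proof}

Now let $M$ satisfy Assumption \ref{ass} and let $\omega$ be thick. By doubling we may assume $R\ge1$. Given $u\in C_c^\infty(M)$, choose the pole $o$ at distance greater than $R+2$ from its support. By Lemma \ref{geom}, \eqref{res} holds with constants independent of $u$. Since $C_c^\infty(M)$ is a core for $\Delta$, it holds on the whole domain of $\Delta$.

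If $u$ is as in \eqref{window} and $\Lambda\ge\lambda_0$, then $\|(\Delta+\Lambda^2)u\|\le3c\Lambda(\log\Lambda)^{-1}\|u\|$. For small $c$ this term is absorbed in \eqref{res}. For $\Lambda\le\lambda_0$ we use \eqref{spec}, which holds by Appendix \ref{appA}. Hence (1) implies (2).

The next lemma is proved in Appendix \ref{appB}.

\begin{lemma}\label{abstract}
Let $M$ have bounded curvature and let $\omega$ be thick. Suppose that for $\lambda\ge\lambda_0$ and all $u$ in the domain of $\Delta$,
\[
\|u\|\le m(\lambda)\|(\Delta+\lambda^2)u\|+C_1\|u\|_\omega ,
\]
where $m$ decreases to $0$. Then there are $\varepsilon_0,C>0$ with the following property. Let $I$ be an interval of length $T\le1$ with $|E\cap I|\ge(1-\varepsilon_0)T$. Let $\lambda\ge\max(\lambda_0,(\varepsilon_0T)^{-1})$ satisfy $m(\lambda)\le\varepsilon_0T$. Then \eqref{obs} holds with $C_E=e^{C\lambda}$.
\end{lemma}

By the Lebesgue density theorem, every set of positive measure admits such an interval $I$. So (1) implies (3), which implies (4). For $E=(0,T)$ and $m(\lambda)=C\log\lambda/\lambda$ we can take $\lambda=C'T^{-1}\log(2+T^{-1})$. This gives the stated cost.

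\subsection{Proof of Lemma \ref{plane}}\label{s2}

In this subsection norms and scalar products are those of $L^2(dr\,d\theta)$ unless stated otherwise, and a prime denotes $\partial_r$.

\medskip\noindent\emph{Step 1: two tangential operators.}
Put $\zeta=\frac12\nabla_T\log J$. For $r\ge1$, let $L_r$ and $\tilde L_r$ be the non-negative self-adjoint operators on $L^2(\Sigma,d\theta)$ with quadratic forms
\[
q_r(w)=\int_\Sigma|\nabla_Tw|^2\,d\theta,\qquad
\tilde q_r(w)=\int_\Sigma|\nabla_Tw-w\zeta|^2\,d\theta .
\]
They are elliptic differential operators that depend smoothly on $r$. We write $L$ and $\tilde L$ for their action slice by slice. A direct computation gives
\[
J^{1/2}\Delta J^{-1/2}=\partial_r^2-\tilde L-W,\qquad W=\tfrac12H'+\tfrac14H^2 .
\]
The function $W$ is bounded, because $H'=-|S|^2-\mathrm{Ric}(\partial_r,\partial_r)$. Therefore
\begin{equation}\label{f}
f:=v''+(\lambda^2-\tilde L)v\quad\text{satisfies}\quad\|f\|\le C\lambda\delta,\qquad\text{and}\qquad\|v'\|\le C\lambda .
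\end{equation}
The second bound follows by pairing $f$ with $v$.

Since $S\ge a$, the inverse metric satisfies $(g_r^{-1})'\le-2a\,g_r^{-1}$. The $r$-derivative of the one-form dual to $\zeta$ is half the tangential differential of $H$, which is bounded. So is $\zeta$. By Cauchy--Schwarz we get, in the sense of forms,
\begin{equation}\label{forms}
L'\le-aL,\qquad\tilde L'\le-a\tilde L+c_0,\qquad L\le2\tilde L+c_0
\end{equation}
for some constant $c_0$.

\medskip\noindent\emph{Step 2: a monotonicity formula.}
Let $\cL$ be $L$ or $\tilde L$, so that $\cL'\le-a\cL+\kappa$ with $\kappa=0$ or $\kappa=c_0$. For $t>0$ put $Q_t=t(t+\cL)^{-1}$. Then $0\le Q_t\le1$, and
\[
Q_t(\lambda^2-\cL)=(\lambda^2+t)Q_t-t,\qquad
Q_t'=-t(t+\cL)^{-1}\cL'(t+\cL)^{-1}\ge a\frac{t\cL}{(t+\cL)^2}-\frac\kappa t .
\]
Differentiate in $r$ the energy
\[
\langle Q_tv',v'\rangle_{L^2(\Sigma)}+\langle Q_t(\lambda^2-\cL)v,v\rangle_{L^2(\Sigma)},
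\]
and integrate over $r$. As $v$ has compact support, we find
\[
\langle Q_t'v',v'\rangle+(\lambda^2+t)\langle Q_t'v,v\rangle
=-2\operatorname{Re}\langle Q_tv',\,v''+(\lambda^2-\cL)v\rangle .
\]
Hence
\begin{equation}\label{mono}
a(\lambda^2+t)\Big\langle\frac{t\cL}{(t+\cL)^2}v,v\Big\rangle
\le2\big|\langle Q_tv',\,v''+(\lambda^2-\cL)v\rangle\big|
+\frac\kappa t\big(\|v'\|^2+\lambda^2+t\big).
\end{equation}

\medskip\noindent\emph{Step 3: the tangential frequency is small.}
We use \eqref{mono} three times. Recall that $\lambda^{-1}\le\delta\le1$.

First take $\cL=\tilde L$ and let $t\to\infty$. By \eqref{f}, $\langle\tilde Lv,v\rangle\le C\lambda^2\delta$. With \eqref{forms} this gives
\begin{equation}\label{grad}
\|\nabla_Tv\|\le C\lambda\sqrt\delta .
\end{equation}

Next keep $\cL=\tilde L$, divide \eqref{mono} by $t(\lambda^2+t)$, and integrate over $t\ge\tau$, where $\tau\ge1$. We have
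\[
\int_\tau^\infty\frac{x\,dt}{(t+x)^2}=\frac x{\tau+x},\qquad
\int_1^\infty\frac{dt}{t(\lambda^2+t)}=\frac{\log(1+\lambda^2)}{\lambda^2}.
\]
It follows that $\langle\tilde L(\tau+\tilde L)^{-1}v,v\rangle\le C\delta\log\lambda+C/\tau$. The function $x\mapsto x/(\tau+x)$ is operator monotone, so the last inequality in \eqref{forms} yields
\begin{equation}\label{high}
\Big\langle\frac L{\tau+L}v,v\Big\rangle
\le2\Big\langle\frac{\tilde L}{\tau+\tilde L}v,v\Big\rangle+\frac{c_0}\tau
\le C\delta\log\lambda+\frac C\tau .
\end{equation}

Finally take $\cL=L$, so that $\kappa=0$, and let $t\ge1$. Now $v''+(\lambda^2-L)v=f+(\tilde L-L)v$. The function $w=Q_tv'$ satisfies $\|w\|\le C\lambda$ and $\|\nabla_Tw\|\le C\sqrt t\,\lambda$. Comparing the two quadratic forms and using \eqref{grad}, we obtain
\[
|\langle w,(\tilde L-L)v\rangle|\le C\big(\|\nabla_Tv\|\,\|w\|+\|\nabla_Tw\|+\|w\|\big)\le C\lambda^2\sqrt{t\delta}.
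\]
The term $\langle w,f\rangle$ obeys the same bound. Divide \eqref{mono} by $t(\lambda^2+t)$ and integrate over $1\le t\le\tau$:
\[
\Big\langle\Big(\frac L{1+L}-\frac L{\tau+L}\Big)v,v\Big\rangle\le C\sqrt{\tau\delta}.
\]
Adding \eqref{high} and choosing $\tau=\delta^{-1/3}$, we conclude that
\begin{equation}\label{key}
\Big\langle\frac L{1+L}v,v\Big\rangle\le C\big(\delta\log\lambda+\delta^{1/3}\big).
\end{equation}

\medskip\noindent\emph{Step 4: reduction to an ordinary differential equation.}
By the Gauss equation, $(\Sigma,g_{r_j})$ has uniformly bounded curvature. Volume doubling and the Poincar\'e inequality (Appendix \ref{appA}) therefore hold on $D_j$ with uniform constants. They also hold for the measure $d\theta$, since $J$ is comparable to a constant there.

Let $\psi_j$ be the multiple of $(1-d_{g_{r_j}}(\cdot,\theta_j))_+$ with $\int\psi_j\,d\theta=1$. It is supported in $D_j$, and the $L^2(d\theta)$ norms of $\psi_j$ and $\nabla_T\psi_j$ are at most $C|D_j|^{-1/2}$. Set
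\[
m_j(r)=\int_\Sigma v(r,\theta)\psi_j(\theta)\,d\theta,\qquad v_0=(1+L)^{-1}v .
\]
The Poincar\'e inequality, applied to $v_0$ on each slice, gives
\[
\int_{\cB_j}|v-m_j|^2\le C\int_{\cB_j}\big(|v-v_0|^2+|\nabla_Tv_0|^2\big).
\]
The spectral theorem gives $\|v-v_0\|^2+\|\nabla_Tv_0\|^2=\langle L(1+L)^{-1}v,v\rangle$. By bounded overlap and \eqref{key},
\begin{equation}\label{mj}
\sum_j\int_{\cB_j}|v-m_j|^2\le C\big(\delta\log\lambda+\delta^{1/3}\big).
\end{equation}
Testing \eqref{f} against $\psi_j$ shows that
\[
m_j''+\lambda^2m_j=\int_\Sigma f\psi_j\,d\theta+\tilde q_r(v,\psi_j).
\]
Let $p_j$ solve $p_j''+\lambda^2p_j=0$ with the same Cauchy data as $m_j$ at $r_j$. Duhamel's formula gives
\[
\int_{\cB_j}|m_j-p_j|^2\le C\lambda^{-2}\int_{\cB_j}\big(|f|^2+|\nabla_Tv|^2+|v|^2\big).
\]
By \eqref{f} and \eqref{grad}, the sum over $j$ is at most $C\delta$. Together with \eqref{mj}, this proves \eqref{pw}. \qed

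\subsection{Proof of Lemma \ref{geom}}\label{s3}

Hessian comparison gives $a\coth(ar)\le S\le b\coth(br)$. It remains to bound the tangential derivatives.

Consider a one-parameter family of rays from $o$. A dot denotes the derivative in the parameter, and $Y$ is the corresponding Jacobi field. The bounds on $S$ imply
\begin{equation}\label{jac}
|Y(s)|\le e^{-a(r-s)}|Y(r)|\quad(s\le r),\qquad|Y'(s)|\le C|Y(\max(s,1))|.
\end{equation}
Choose orthonormal frames normal to the rays and parallel along them, whose parameter derivative at $o$ is at most $|Y'(0)|$. In these frames, view $S$ and $\mathcal K=\mathrm{Rm}(\cdot,\partial_r)\partial_r$ as symmetric matrices.

At distance $s$, the covariant parameter derivative of $\partial_r$ is $Y'(s)$. That of a frame vector has norm at most $|Y'(0)|+C\int_0^s|Y|$. Since $\mathrm{Rm}$ and $\nabla\mathrm{Rm}$ are bounded, \eqref{jac} gives
\[
\|\dot{\mathcal K}(s)\|\le C|Y(\max(s,1))|.
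\]
Let $A$ be the Jacobi matrix with $A(0)=0$ and $A'(0)=\mathrm{Id}$, so that $A'=SA$. Differentiating the Riccati equation $S'+S^2+\mathcal K=0$ in the parameter, we get
\[
(A^{\mathsf T}\dot SA)'=-A^{\mathsf T}\dot{\mathcal K}A .
\]
The matrix $A^{\mathsf T}\dot SA$ vanishes at $r=0$. Also $\|A(s)A(r)^{-1}\|\le1$ for $s\le r$, by \eqref{jac}. Therefore
\[
\|\dot S(r)\|\le\int_0^r\|\dot{\mathcal K}(s)\|\,ds\le C|Y(\max(r,1))|.
\]
Now $\dot H=\operatorname{tr}\dot S$ and $(\log J)^{\displaystyle\cdot}=\int_0^r\dot H\,ds$. For $r\ge1$ both are $O(|Y(r)|)$. Since $Y(r)$ is an arbitrary tangent vector to the sphere, \eqref{exp} follows. \qed

\subsection{Necessary condition}\label{s4}

Here we only use that $M$ has bounded curvature and positive injectivity radius. Fix $z\in M$ and put $\rho=d(\cdot,z)$. The embedding $H^1\subset L^{2n/(n-1)}$ and H\"older's inequality give, for every $R>0$,
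\begin{equation}\label{nec}
\|u\|_\omega^2\le R^{-2}\|\rho u\|^2+C\vol(\omega\cap B(z,R))^{1/n}\|u\|_{H^1}^2 .
\end{equation}
Let $\varphi_z$ be the $L^2$-normalized multiple of $(1-\rho)_+$, and let $u(t)=e^{it\Delta}\varphi_z$. The norm $\|u(t)\|_{H^1}$ is conserved and is bounded uniformly in $z$. For bounded truncations $\tilde\rho$ of $\rho$ we have $\big|\frac d{dt}\|\tilde\rho u\|^2\big|\le4\|\tilde\rho u\|\,\|\nabla u\|$. Hence $\|\rho u(t)\|\le1+C|t|$.

Assume (4). Applying \eqref{nec} to $u(t)$ gives
\begin{equation}\label{nec2}
1\le CR^{-2}+C\vol(\omega\cap B(z,R))^{1/n},
\end{equation}
with $C$ independent of $z$ and $R$. Fixing $R$ large shows that $\omega$ is thick.

Assume (2) instead. Choose $\Lambda_0$ with $\|\Pi_{[0,\Lambda_0]}\varphi_z\|\ge1/2$ for all $z$. Take finitely many $\chi_i\in C_c^\infty(\R)$ with $\sum\chi_i=1$ on $[0,\Lambda_0^2]$, such that each $\chi_i(-\Delta)$ has its range in one window of \eqref{window}. For every $z$, one of the functions $u=\chi_i(-\Delta)\varphi_z$ has norm at least $c$. By Fourier inversion and the bounds on $u(t)$, it satisfies $\|u\|_{H^1}+\|\rho u\|\le C$. Then \eqref{window} and \eqref{nec} give \eqref{nec2} again. This completes the proof of Theorem \ref{main}. \qed

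\section{Proofs of Theorems \ref{sharp}, \ref{que} and \ref{cc}}\label{other}

\subsection{Optimality of the width}

Use coordinates $(x,y)\in\R^{n-1}\times(0,\infty)$ on $\mathbb H^n$. Let $\omega$ be the set of points at distance greater than $1$ from the axis $\{x=0\}$. Every ball of radius $4$ contains a unit ball lying in $\omega$, so $\omega$ is thick.

Write $t=\log y$ and $u=y^{(n-1)/2}v$. This identifies $L^2(\mathbb H^n)$ with $L^2(dt\,dx)$, and $\Delta$ with $\partial_t^2+e^{2t}\Delta_x-(n-1)^2/4$. Take nonzero $\chi\in C_c^\infty(0,1)$ and $\phi\in C_c^\infty(\{|x|<1\})$, and set
\[
v=\chi(t/T)\,\phi(x)\,e^{i\Lambda t},\qquad T=\tfrac14\log\Lambda .
\]
Then $u$ vanishes on $\omega$, and $\|(\Delta+\Lambda^2)u\|\le C(\Lambda/T+e^{2T})\|u\|$. Hence $\|(\sqrt{-\Delta}-\Lambda)u\|\le C\|u\|/\log\Lambda$. If $w\log\Lambda\to\infty$, projecting $u$ onto the window $[\Lambda-w,\Lambda+w]$ changes it by $o(\|u\|)$. This proves Theorem \ref{sharp}(a). \qed

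\subsection{Pinching alone is not enough}

We may assume $\varepsilon<1$. On $\R^2$ consider
\[
g=dt^2+J^2dx^2,\qquad J=e^{t+h(t,x)},\qquad h\ge0,\qquad|h_t|+|h_{tt}|\le\varepsilon/3 .
\]
This metric is complete, because it dominates $dt^2+e^{2t}dx^2$. Its curvature $-(1+h_t)^2-h_{tt}$ lies in $[-1-\varepsilon,-1+\varepsilon]$, however fast $h$ oscillates in $x$. We use this freedom to put most of the area in a set of small $dt\,dx$ measure.

\medskip\noindent\emph{The metric.}
For each integer $k\ge10$, choose $\ell$ large and $\psi\in C_c^\infty((-\ell/2,3\ell/2))$ with $0\le\psi\le k$, with $\psi=k$ on $[0,\ell]$, and with $|\psi'|+|\psi''|\le\varepsilon/6$. Let $G:\R\to[0,1]$ be smooth and $1$-periodic. We require that in each period $G=1$ on an interval of length $1/k$, and $G=0$ outside an interval of length $2/k$. With $K=e^{\ell+2k}$, put
\[
h_k(t,x)=\sum_{j\in\mathcal J_k}\psi(t-j\ell)\,G(Ke^{j\ell}x),\qquad
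\mathcal S_k=\bigcup_{j\in\mathcal J_k}[j\ell,(j+1)\ell]\times\R .
\]
Here $\mathcal J_k$ is a finite interval of positive integers, to be chosen. For each $t$ at most two terms of the sum are nonzero. We choose the $\mathcal J_k$ successively, so that the $t$-supports of the $h_k$ are disjoint and tend to infinity. Set
\[
h=\sum_kh_k,\qquad\omega=\R^2\setminus\bigcup_k\{(t,x)\in\mathcal S_k:\ h(t,x)<k/2\}.
\]

\medskip\noindent\emph{Thickness.}
Let $t\in[j\ell,(j+1)\ell]$ with $j\in\mathcal J_k$. Consider a horizontal segment at height $t$ of Euclidean length $P=(Ke^{j\ell})^{-1}$. Its $g$-length is at most $e^{t+2k}P\le1$. Its part outside $\omega$ has $g$-length at most $e^{t+k/2}P$. Its part inside $\omega$ has $g$-length at least $e^{t+k}P/k$, which is larger. Hence every horizontal segment of $g$-length $4$, at any height, meets $\omega$ in $g$-length at least $1$. By Fubini's theorem $\vol(\omega\cap B(z,5))\ge2$ for all $z$, and $\omega$ is thick.

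\medskip\noindent\emph{Quasimodes.}
Write $\mathcal S_k=[t_0,t_0+T]\times\R$ and $D=e^{-t}\partial_x$. On $\mathcal S_k$, the iterated derivatives of $h$ along $\partial_t$ and $D$ are bounded by constants that depend on $k$ but not on $\mathcal J_k$. We denote such constants by $C_k$. With $v=J^{1/2}u$,
\[
J^{1/2}\Delta u=v_{tt}+\partial_x(J^{-2}v_x)-Wv,
\]
where $W$ is real and satisfies derivative bounds of the same kind. Let $\Phi=-\frac12\int_{t_0}^tW(s,x)\,ds$. Since $|\partial_x^mW(s,x)|\le C_ke^{ms}$ for $m=1,2$, we have
\[
|\Phi_t|+|\Phi_{tt}|+|D\Phi|+|D^2\Phi|\le C_k .
\]
Fix a nonzero $\chi\in C_c^\infty(0,1)$ and take
\[
v=\chi\Big(\frac{t-t_0}T\Big)\,\chi(x)\,e^{i\lambda t+i\Phi/\lambda}.
\]
In $(\Delta+\lambda^2)u$, the term $-2\Phi_t$ cancels $-W$. Derivatives of the cutoffs contribute $O(\lambda/T+e^{-t_0})$, and all other terms are $O(1/\lambda)$. So if $T\ge\lambda^2$ and $t_0\ge\lambda\ge1$, then $\|(\Delta+\lambda^2)u\|\le C_k\lambda^{-1}\|u\|$.

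Choose $\lambda=\lambda_k\ge kC_k$, and then $\mathcal J_k$ so that these conditions hold. For each $t$, the set $\{x\in[0,1]:h(t,x)>0\}$ has measure at most $C/k$, with $C$ absolute. After normalization we obtain functions $u_k$ with
\[
\|u_k\|=1,\qquad\|(\Delta+\lambda_k^2)u_k\|\le1/k,\qquad\|u_k\|_\omega^2\le C/k .
\]
Thus $\|e^{is\Delta}u_k\|_\omega\le|s|/k+Ck^{-1/2}$ for all times $s$. This proves Theorem \ref{sharp}(b). \qed

\subsection{Equidistribution}

By density we may assume $u_k\in C_c^\infty(M)$. Choose poles $o_k$ at distance at least $k$ from the supports. For every fixed $R$, the right side of \eqref{pw} tends to $0$. By \eqref{cos}, applied with $\omega=M$,
\begin{equation}\label{sum}
\sum_j(|\alpha_j|+|\beta_j|)^2|\cB_j|\le C_R .
\end{equation}
Let $\sigma_k$ be the image of $|u_k|^2d\vol$ under the map $y\mapsto dp(\nabla r(y))$ to the unit tangent bundle $SX$. Let $\sigma$ be any weak limit. We show that $\sigma$ is the normalized Liouville measure.

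\medskip\noindent\emph{Invariance.}
Let $F\in C^1(SX)$, put $\tilde F=F(dp(\nabla r))$, and let $g^s$ be the geodesic flow. Fix $s_0>0$ and use Lemma \ref{plane} with $R=s_0+2$. Take a partition of unity $(\phi_j)$ subordinate to the balls of radius $2$ about the points of the net, with uniformly bounded gradients. For $0\le s\le s_0$,
\begin{align*}
\int F\circ g^s\,d\sigma_k
&=\sum_j\int\phi_j\tilde F\,|v(r-s,\theta)|^2\,dr\,d\theta\\
&=\sum_j\int\phi_j\tilde F\,|p_j(r-s)|^2\,dr\,d\theta+o(1)\\
&=\sum_j(|\alpha_j|^2+|\beta_j|^2)\int\phi_j\tilde F\,dr\,d\theta+o(1).
\end{align*}
In the last step we integrated the terms $e^{\pm2i\lambda r}$ by parts and used \eqref{sum}. The main term does not depend on $s$, so $\sigma$ is invariant.

\medskip\noindent\emph{Absolute continuity on unstable leaves.}
Now take $R=1$. By \eqref{pw} and \eqref{sum},
\begin{equation}\label{dom}
|u_k|^2\le\sum_jc_j\mathbf 1_{B(z_j,1)}+e_k,\qquad\sum_jc_j\le C,\qquad\|e_k\|_{L^1(M)}\to0,
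\end{equation}
where $c_j\ge0$ and only balls that meet the support of $u_k$ appear.

Let $\nu_{z,o}$ be the image in $SX$ of the volume on $B(z,1)$ under the gradient of the distance to $o$. For $o$ in the boundary at infinity $\partial M$, use the Busemann function instead. This measure depends continuously on $(z,o)$, for $o\in M\cup\partial M$ outside $B(z,2)$. Deck transformations move each $z_j$ into a fixed compact set, and they send $o_k$ to points that tend to infinity with $k$. Passing to the limit in \eqref{dom}, we get
\[
\sigma\le\int\nu_{z,\xi}\,d\mathbb P(z,\xi)
\]
for some finite measure $\mathbb P$ on $M\times\partial M$.

Each $\nu_{z,\xi}$ is absolutely continuous on a weak unstable leaf. By Anosov's theorem (Appendix \ref{appA}), the forward orbit of $\sigma$-almost every point therefore equidistributes for the Liouville measure. Since $\sigma$ is an invariant probability measure, it equals the Liouville measure.

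This proves Theorem \ref{que} for continuous $V$. By \eqref{dom}, the image of $|u_k|^2d\vol$ on $X$ is at most $C\,d\vol$ plus a measure of mass $o(1)$. The case $V\in L^\infty(X)$ follows by bounded approximation in $L^1(X)$. \qed

\subsection{Convex cocompact manifolds}

Such a manifold has bounded curvature and positive injectivity radius, so Subsection \ref{s4} shows that (4) implies (1). It remains to show that (1) implies (3).

Take a compact convex neighbourhood of the convex core whose boundary $\Sigma$ is smooth, with shape operator $S_0>0$. Its exterior is $(0,\infty)\times\Sigma$ in normal coordinates, with
\[
S=(\tanh r+S_0)(1+S_0\tanh r)^{-1},\qquad J=\det(\cosh r+S_0\sinh r).
\]
This is an expanding region. Let $\chi_1\in C_c^\infty(M)$ equal $1$ near the complement of $\{r>R+2\}$, and let $\chi\in C_c^\infty(M;[0,1])$ equal $1$ near the support of $\chi_1$.

For $u\in C_c^\infty(M)$ put $f=(\Delta+\lambda^2)u$. Integration by parts gives $\|[\Delta,\chi_1]u\|\le C\lambda\|\chi u\|+C\lambda^{-1}\|f\|$. Applying Proposition \ref{resprop} to $(1-\chi_1)u$, we obtain
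\begin{equation}\label{cut}
\|u\|\le C\frac{\log\lambda}\lambda\|f\|+C\log\lambda\,\|\chi u\|+C\|u\|_\omega .
\end{equation}
Let $\mathcal R=(\Delta+\lambda^2+i\sqrt\lambda)^{-1}$. By Appendix \ref{appA}, $\|\chi\mathcal R\chi\|\le C\lambda^{-3/4}$ for large $\lambda$. The resolvent identity gives
\[
\|\chi\mathcal R\|^2=\lambda^{-1/2}\|\operatorname{Im}(\chi\mathcal R\chi)\|\le C\lambda^{-5/4}.
\]
Since $u=\mathcal R(f+i\sqrt\lambda\,u)$, it follows that $\|\chi u\|\le C\lambda^{-5/8}\|f\|+C\lambda^{-1/8}\|u\|$. Inserting this in \eqref{cut}, we find for large $\lambda$
\[
\|u\|\le C\lambda^{-1/2}\|(\Delta+\lambda^2)u\|+C\|u\|_\omega .
\]
Lemma \ref{abstract} now gives (3). \qed

\appendix

\section{Results quoted in the proofs}\label{appA}

\noindent\emph{Spectral estimate and heat observability} \cite[Theorem 1.3, Proposition 1.5]{DLR}; see \cite{Rou} for $\mathbb H^2$. If $M$ is complete with bounded sectional curvature and $\omega$ is thick, then \eqref{spec} holds. Moreover, for all $s>0$ and $u\in L^2(M)$,
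\begin{equation}\label{heat}
\|e^{s\Delta}u\|^2\le e^{C(1+1/s)}\int_0^s\|e^{t\Delta}u\|_\omega^2\,dt .
\end{equation}

\smallskip\noindent\emph{Poincar\'e inequality} \cite{Bus}. On a complete manifold with Ricci curvature bounded below, every ball $B$ satisfies $\int_B|w-w_B|^2\le C\int_B|\nabla w|^2$, where $w_B$ is the mean of $w$. The constant is bounded in terms of the dimension, the Ricci bound and the radius.

\smallskip\noindent\emph{Anosov's theorem} \cite{Ano}. The geodesic flow of a closed negatively curved manifold is ergodic, and its strong stable foliation is absolutely continuous. Hence, on every weak unstable leaf, Lebesgue-almost every point has a forward orbit that equidistributes for the Liouville measure.

\smallskip\noindent\emph{Resolvent bounds.} Let $M$ be as in Theorem \ref{cc}, let $\chi\in C_c^\infty(M)$ and let $\epsilon>0$. For $0<\operatorname{Im}s\le1$ and $\operatorname{Re}s$ large,
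\[
\big\|\chi\big(-\Delta-\tfrac{(n-1)^2}4-s^2\big)^{-1}\chi\big\|\le C|s|^{-1+\epsilon}.
\]
This is proved in \cite{BD} for $n=2$, and in \cite{DZ} when the limit set has dimension less than $(n-1)/2$.

\section{The resolvent estimate implies observability}\label{appB}

We prove Lemma \ref{abstract}. The high frequencies are handled as in \cite{BZ}. The low frequencies are reached by continuing the solution to imaginary times, where \eqref{heat} applies. Let $\|u_0\|=1$, and set
\[
u(t)=e^{it\Delta}u_0,\qquad\cO^2=\int_E\|u(t)\|_\omega^2\,dt .
\]

\medskip\noindent\emph{High frequencies.}
Rescale a fixed bump function to get $\chi\in C_c^\infty(I)$ with $\|\chi\|_{L^2}=1$, $|\chi|\le CT^{-1/2}$ and $\|\chi'\|_{L^2}\le C/T$. Define
\[
U(\mu)=(2\pi)^{-1/2}\int e^{i\mu t}\chi(t)u(t)\,dt=\hat\chi(\mu+\Delta)u_0 ,
\]
where $\hat\chi$ is the same transform of $\chi$. Then $\int\|U\|^2d\mu=1$, and $(\Delta+\mu)U$ is the transform of $i\chi'u$. Apply the hypothesis at frequency $\sqrt\mu$ for each $\mu\ge\lambda^2$. By Plancherel's theorem,
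\[
\int_{\mu\ge\lambda^2}\|U\|^2d\mu
\le C\frac{m(\lambda)^2}{T^2}+\frac CT\int_I\|u(t)\|_\omega^2\,dt
\le C\varepsilon_0+\frac CT\cO^2 .
\]
By the spectral theorem,
\[
\int_{\mu<\lambda^2}\|U\|^2d\mu
\le\|\Pi_{[0,2\lambda]}u_0\|^2+\int_{|\mu|\ge3\lambda^2}|\hat\chi|^2d\mu
\le\|\Pi_{[0,2\lambda]}u_0\|^2+C\varepsilon_0^2 .
\]
Fixing $\varepsilon_0\le1/2$ small enough, we obtain
\begin{equation}\label{hf}
1\le CT^{-1}\cO^2+2\|\Pi_{[0,2\lambda]}u_0\|^2 .
\end{equation}

\medskip\noindent\emph{Low frequencies.}
The function $F(z)=\mathbf 1_\omega e^{iz\Delta}u_0$ is holomorphic for $\operatorname{Im}z<0$, continuous up to the real axis, and bounded by $1$ in norm. Put $s_0=1/\lambda\le T$, and let $P_s(t)=s/(\pi(s^2+t^2))$ be the Poisson kernel.

For $t\in I$ we have $\int_IP_{s_0}(t-t_0)\,dt_0\ge1/8$. By averaging, some $t_0\in I$ satisfies $\int_EP_{s_0}(t-t_0)\,dt\ge1/16$. Hence
\[
\int_EP_s(t-t_0)\,dt\ge\tfrac1{64}\qquad\text{for }s_0\le s\le2s_0 .
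\]
The function $\log\|F\|$ is subharmonic and non-positive, and $\|P_s\|_{L^2}\le C\sqrt\lambda$ for these $s$. Jensen's inequality therefore gives
\[
\|F(t_0-is)\|\le(C\sqrt\lambda\,\cO)^{1/64},\qquad s_0\le s\le2s_0 .
\]
Now $F(t_0-is)=\mathbf 1_\omega e^{s\Delta}u(t_0)$. Apply \eqref{heat}, in time $s_0$, to $e^{s_0\Delta}u(t_0)$:
\[
\|\Pi_{[0,2\lambda]}u_0\|\le e^{8\lambda}\|e^{2s_0\Delta}u(t_0)\|\le e^{C\lambda}\cO^{1/64}.
\]
Combined with \eqref{hf} and $T^{-1}\le\lambda$, this forces $\cO\ge e^{-C\lambda}$. \qed

\end{document}
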